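\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\op}[1]{\mbox{\sc #1}}
\newcommand{\lo}{\mathop{\rm lo}\nolimits}
\newcommand{\hi}{\mathop{\rm hi}\nolimits}
\newcommand{\Paragraph}[1]{\medskip\noindent{\bf #1.\ }}

\title{\bf Exact Shortest Paths from an Approximately Ordered Queue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matias, Vitter and Young showed that Dijkstra's algorithm, run with an approximate van Emde Boas data structure, finds $(1+\epsilon)$-approximate distances in a directed graph in $O(m\log\log n)$ time. We give a queue that is approximate in a different sense. It leaves keys unchanged, and it uses the graph to decide which vertices may be processed out of order.

With this queue, \emph{exact} single-source distances in a directed graph with nonnegative integer weights can be computed on a word {\sc ram} in $O(m(\log\log\log n)^4)$ expected time, for every word size. The best previous bounds, exact or with error $1/\mathrm{polynomial}(n)$, were $O(m+n\log\log n)$ and $O(m\sqrt{\log\log n})$. On sparse graphs the new algorithm is faster than any known algorithm for sorting $n$ words of arbitrary size. Whether linear time is possible remains open.
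\end{abstract}

\section{Introduction}

The approximate van Emde Boas data structure of Matias, Vitter and Young~\cite{MVY} gains speed by treating nearly equal keys as equal. They proved it equivalent to exact predecessor search in a smaller universe, and the optimal cost of that problem is now known~\cite{PT}. We therefore turn to their theorem on shortest paths \cite[Theorem~2.2]{MVY}, where the queue need not be a general-purpose one.

Let the graph be directed, with $n$ vertices, $m$ edges and nonnegative integer weights that fit in a word. Assume that every vertex is reachable from the source. The bounds that hold for all word sizes are as follows:
\[
\begin{tabular}{|l||c|c|}\hline
 & error & time\\ \hline\hline
Matias, Vitter and Young \cite{MVY} & $1/\mathrm{polynomial}(n)$ & $O(m\log\log n)$\\ \hline
Thorup \cite{Tho04} & none & $O(m+n\log\log n)$\\ \hline
Han and Thorup \cite{HT}, with \cite{Tho07} & none & $O(m\sqrt{\log\log n})$ expected\\ \hline
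this paper & none & $O(m(\log\log\log n)^4)$ expected\\ \hline
\end{tabular}
\]
The earlier bounds all come from faster priority queues, and a priority queue cannot be faster than sorting. Our queue does not sort.

\subsection{Description of the data structure}

Keys pass through a stack of nested intervals, called \emph{windows}. A linear-time splitting routine of Han and Thorup reduces the number of keys per window by a constant power, so $L=O(\log\log n)$ levels suffice. Sending every key through every level would cost $L$ per key. We avoid this by examining the edges that are short compared with the current window.

If the short edges from a vertex lead only into a small closed region, that region cannot affect the rest of the graph during the window. We \emph{postpone} it until the window ends. Otherwise the vertex can be placed in a large tree of short edges. The keys in one tree descend together as a \emph{bundle}, and the bundle divides only when the endpoints of a tree edge fall into different windows.

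Building these trees afresh at every level would again cost $L$ per vertex. We build the forest of level $l$ from pieces of an older forest, the one whose level is $l$ with its lowest 1-bit cleared. An edge then causes work only if it is usable at the older level and unusable later, and this happens for $O(\log L)$ levels $l$. Each tree fits in one word, so a whole piece can be copied or searched in constant time, even if it contains directed cycles.

\subsection{Outline}

Section~\ref{sec:app} states the results. Section~\ref{sec:rel} discusses earlier work, and Section~\ref{sec:model} fixes the model and the tools we cite. Section~\ref{sec:queue} constructs the queue and proves the main theorem. Section~\ref{sec:con} lists what remains open.

\section{Applications}\label{sec:app}

\subsection{Exact shortest paths}

\begin{theorem}\label{thm:main}
Given a directed graph with nonnegative word-size integer weights, the distances from a source can be computed in $O(n+m(\log\log\log n)^4)$ expected time. The output is always exact.
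\end{theorem}

The proof occupies Section~\ref{sec:queue}. Thorup's algorithm~\cite{Tho04} is linear when $m\ge n\log\log n$, so the gain is on sparse graphs. There the previous factor $\sqrt{\log\log n}$ drops exponentially, up to a polynomial.

\subsection{Approximate shortest paths}

For moderate errors, linear time is easy. The following observation is in the spirit of timing wheels~\cite{VL} and may be folklore. We include it because it shows for which errors the problem is still open.

\begin{theorem}\label{thm:approx}
With $b$-bit words and $1/\epsilon\le b^{O(1)}$, distances can be computed within a factor $1+\epsilon$ in $O(n+m)$ time.
\end{theorem}

\Paragraph{Analysis}
When Dijkstra's algorithm relaxes an edge of weight $w$, round the new key up to a multiple of $\delta$, the largest power of two that is at most $\max(1,\epsilon w)$. Each edge is relaxed once, so the run is exact for weights that have grown by a factor of at most $1+\epsilon$. Keys rounded with a given $\delta$ lie within $O(\delta/\epsilon)$ of the current minimum. Hence the queue holds $O(b/\epsilon)$ distinct keys. An ordered set of size $b^{O(1)}$ can be maintained in constant time per operation~\cite{PT}. \qed

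\section{Related work}\label{sec:rel}

\Paragraph{Integer weights}
Thorup~\cite{Tho99} solved the undirected problem in linear time. Hagerup~\cite{Hag} carried his component hierarchy over to directed graphs in $O(n+m\log b)$ time. Orlin and V\'egh~\cite{OV} answer directed queries in linear time after $O(m\sqrt n\log n)$ preprocessing.

\Paragraph{Real weights}
The closest work is that of Duan, Mao, Mao, Shu and Yin~\cite{DMMSY} and of Duan, Mao, Shu and Yin~\cite{DMSY}, who beat comparison sorting on sparse directed graphs. We take three ideas from them: recursing on partially sorted ranges, grouping frontier vertices by trees, and charging the division of a group to a tree edge whose endpoints are separated. Their trees are regrown at every level of the recursion. The main new step here is to reuse them across levels.

The best directed bound we know for real weights is $O(n\sqrt{\log n}(\log\log n)^{1/4})$ when $m=O(n)$. It is due to Grishin and Zabokritskiy~\cite{GZ}, who also pack local searches into words; see also Cai~\cite{Cai}. For \emph{undirected} graphs with real weights, Gholami and Hajiaghayi~\cite{GH} obtain $O(m+n\log\log\log n)$ expected time.

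\Paragraph{Standard techniques}
We also use binary-counter rebuilding~\cite{BS}, partitions of bounded-degree trees~\cite{Fre}, path-based depth-first search~\cite{Gab}, shifted grids~\cite{HM}, and buffering of insertions~\cite{Tho07}.

\section{Model of computation}\label{sec:model}

We use a {\sc ram} with $b$-bit words, where $b\ge\log n$ and every weight fits in a word. Arithmetic (including multiplication), bitwise operations and drawing a random word take constant time. Logarithms are binary. We cite the following results.

\begin{description}
\item[(T1)] A set of $p$ distinct words can be split deterministically, in $O(p)$ time, into sets $X_1<X_2<\cdots$ of size at most $\sqrt p$~\cite{HT}.
\item[(T2)] A priority queue on at most $p$ words takes $O(\log\log p)$ time per operation~\cite{Tho07,Han}. If $b\ge\log^3p$, it takes constant expected time~\cite{Tho07,AHNR}.
\item[(T3)] A van Emde Boas structure on $\{0,\dots,U\}$ takes $O(\log\log U)$ time per operation, after $O(U)$ initialization~\cite{vEB}.
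\end{description}

\section{The queue}\label{sec:queue}

\subsection{Normal form}

Discard unreachable vertices and all but the lightest of any parallel edges. Replace each vertex by a zero-weight cycle with one vertex per incident edge. From now on $n=O(m)$ is the number of vertices of the resulting graph, whose in-degrees and out-degrees are at most two. We assume that $n$ exceeds a suitable constant. By (T2) we may also assume $b\le\log^3n$.

Number the vertices and replace $w(u,v)$ by $2n^2w(u,v)+n+((v-u)\bmod n)$. The old distances are the new ones divided by $2n^2$ and rounded down. Weights are now positive, and walks from the source $s$ to different vertices have different lengths.

Let $\Lambda=2^h$ be the least power of two above $10\log\log n$, and put
\[
\kappa=\Lambda^2,\qquad K=\kappa^h,\qquad \Gamma=2^{K^2},\qquad \gamma=4K^2\Lambda^2 .
\]
Then $h=O(\log\log\log n)$, $\log K=2h^2$, $K=(\log n)^{o(1)}$ and $2^\gamma=n^{o(1)}$. We aim for time $O(h^4n)$.

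The algorithm makes two random choices. First it multiplies all weights by $2^o$, with $o$ uniform in $\{0,\dots,\gamma-1\}$. Let $J$ be least with $2^{\gamma J}>n\max w$, and note that $J\le2^K$. Then it starts the source at an integer $\sigma$ uniform in $[0,2^{\gamma J})$. We write $d(v)$ for $\sigma$ plus the distance from $s$ to $v$.

An interval $W=[\lo(W),\hi(W))$ is \emph{aligned} if its length $|W|$ is a power of $2^\gamma$ that divides $\lo(W)$. An edge is \emph{$W$-heavy} if its weight is at least $|W|$, and \emph{$W$-light} if its weight is less than $|W|/\Gamma^3$. An \emph{anchor} is the tail of an edge that is neither heavy nor light for some aligned $W$.

An integer is \emph{irregular} if one of its base-$2^\gamma$ digits begins with $2K^2$ ones. This can be tested with $O(1)$ word operations. Put $\mu(W)=|W|/\Gamma^2$. We use two facts repeatedly:
\begin{itemize}
\item A path of at most $\Gamma$ $W$-light edges is shorter than $\mu(W)$.
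\item The integers in $[\lo(W)-\mu(W),\lo(W))$ and in $[\hi(W)-\mu(W),\hi(W))$ are irregular.
\end{itemize}
A vertex is \emph{exceptional} if it reaches, by at most $K$ edges, a vertex $v$ with $d(v)$ irregular. Let $X$ be the number of exceptional vertices plus the number of irregular values among $\sigma$ and the sums $d(u)+w(u,v)$. Let $Y$ be the number of anchors.

An edge makes its tail an anchor with probability $3K^2/\gamma$. Each of the values above is irregular with probability at most $J/\Gamma^2$. Hence
\begin{equation}\label{eq:XY}
\mathbf E[X]\le n/\Gamma,\qquad \mathbf E[Y]\le 2n/\Lambda^2 .
\end{equation}

Finally, for each integer $l$ define $N_l$ and $M_l$ by
\[
\log N_l=(0.9)^l\,\frac{\log n}{K^6},\qquad M_l=N_l^{0.8}.
\]
Thus $M_{l-1}=N_l^{8/9}$. The \emph{levels} run from $l_0$, the largest $l$ with $N_l\ge n$, to $L$, the largest $l$ with $N_l\ge\Gamma^{30}$. We have $l_0<0$, $|l_0|=O(\log K)$, $0<L<\Lambda$ and $\log\log N_L=O(\log K)$. There are fewer than $2\Lambda$ levels.

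\subsection{Windows}

Each vertex has a label, initially $\sigma$ for $s$ and $\infty$ otherwise. A vertex is \emph{waiting}, \emph{postponed} or \emph{finished}. In the last two cases we call it \emph{gone}.

To finish a vertex, relax its outgoing edges. Whenever the label of a waiting vertex decreases, create an \emph{atom}, the pair (key, vertex) whose key is the new label. The source has an initial atom. Atoms that exist at the same time will have distinct keys, so a vertex has at most two atoms at a time.

An \emph{item} is an atom or a \emph{bundle}. A bundle is a nonempty list of items, its \emph{members}, sorted by key. Its key and its vertex are those of its first member.

The algorithm keeps a time $t$ and a stack of open \emph{windows}. These are nested aligned intervals at levels $l_0,l_0+1,\dots$, and a child may have the same interval as its parent. Initially $t=0$, and only the top window $[0,2^{\gamma(J+1)})$ is open. Every item that is not a member of a bundle is held by the deepest open window containing its key.

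Placing a newly created or changed item is called \emph{issuing} it. A \emph{clock} counts the issues. A window of level $l>l_0$ has \emph{timed out} if the clock has advanced by at least $N_l$ since it was opened.

Until the top window is closed, perform the first step below that applies. Here $W$ is the deepest open window and $l$ is its level.
\begin{description}
\item[S1.] If some open window has timed out, take the shallowest one. Close it and its open descendants, deepest first. These windows are \emph{aborted}.
\item[S2.] If $W$ holds no item, set $t=\hi(W)$ and close $W$. This window is \emph{complete}.
\item[S3.] If $l<L$, choose an aligned $Z\subseteq[t,\hi(W))$ that contains the least key in $W$ and the keys of at most $5M_l$ items (Lemma~\ref{lem:pool}). Set $t=\lo(Z)$, open $Z$ as a child of $W$, and hand it those items.
\item[S4.] If $l=L$, remove the atom of least key $k$, set $t=k+1$, and finish its vertex if that vertex is waiting.
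\end{description}

The opening of $Z$ is described in the next two subsections. It regroups items, discards atoms of gone vertices, and may postpone \emph{batches} of at most $K$ waiting vertices \emph{in $Z$}. It obeys one condition:
\begin{equation}\label{eq:batch}
\mbox{every edge leaving a new batch is $Z$-heavy or enters a gone vertex.}
\end{equation}

To \emph{close} $W$, move its items to its parent and process its batches in reverse order of creation. In each batch, finish the unfinished vertex of least label as long as that label is below $t$. Afterwards, return all unfinished vertices of these batches to the waiting state. Issue an atom for each of them that has a finite label and no atom with that key.

\begin{lemma}\label{lem:correct}
Between steps, every waiting vertex has $d(v)\ge t$. Every finished vertex has $d(v)<t$ and was finished with label $d(v)$. When the top window closes, all vertices are finished.
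\end{lemma}

\begin{proof}
We use induction on the steps. Labels and keys are lengths of walks, and every waiting vertex with a finite label has an atom with that key.

A vertex that is gone while $W$ is the deepest window stays gone until $W$ closes. Together with (\ref{eq:batch}), this gives:
\begin{quote}
$(*)$ If $u$ is postponed in $W$, and $v$ is waiting or lies in a later batch, then an edge $(u,v)$ is $W$-heavy. Since $d(u)\ge\lo(W)$, we have $d(u)+w(u,v)\ge\hi(W)$.
\end{quote}

Let $v$ be the waiting vertex of least distance, and suppose that $d(v)$ lies below the end of the deepest window. If $v\ne s$, its predecessor on a shortest path is not waiting, and by $(*)$ it is not postponed. So it is finished. In either case $v$ has an atom with key $d(v)$. This justifies the changes of $t$ in S2--S4. It also shows that a vertex finished in S4 has the correct label.

Now consider a batch during a closing. Let $v$ be its unfinished vertex of least distance, and suppose $d(v)<t$. The predecessor of $v$, if there is one, is not waiting. By $(*)$ it is not postponed in an earlier batch. So it has been finished, and $v$ has label $d(v)$, the least label among the unfinished vertices of the batch. Thus the closing correctly finishes exactly those vertices postponed in $W$ that have $d(v)<t$.

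The final value of $t$ exceeds all distances.
\end{proof}

The windows form a tree. Once a complete window is closed, $t$ has passed it. Therefore \emph{the complete windows containing a given point lie on one path down from the root}.

\subsection{Bundles}

If $2^\nu$ is the lowest 1-bit of $l>0$, put $l^-=l-2^\nu$ and $l^+=l+2^\nu$. The \emph{chain} of $i$ consists of the positive numbers among $i,i^-,(i^-)^-,\dots$. Equivalently, it consists of the $l$ with $l\le i<l^+$. For $0<i<\Lambda$ we have:
\begin{itemize}
\item The chain of $i$ has at most $h$ members.
\item At most $h$ numbers $l<\Lambda$ satisfy $l^-\le i<l$.
\item If $l$ is in the chain of $z$ and $l\le i\le z$, then $l$ is in the chain of $i$.
\end{itemize}

Each window $W$ with level in $[1,L)$ has a forest $F_W$, initially empty. It consists of vertex-disjoint trees, called \emph{gadgets}, each with at most $K$ vertices. Their edges are $W$-light edges of the graph, directed toward the root, and are called \emph{pointers}. The procedure $\op{Fetch}(W,x)$, given in the next subsection, ensures that $x$ is in $F_W$ or is gone.

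To open $Z$ at level $z$, put the items handed to it on a work list. Items issued during the opening also go on this list if their keys lie in $Z$. Repeatedly remove an item $I$ from the list, let $x$ be its vertex, and apply the first rule that fits. The \emph{home} of a bundle is the window that created it.
\begin{description}
\item[R1.] If $I$ is a bundle whose home is closed, discard $I$ and issue its members.
\item[R2.] If $x$ is gone and $I$ is an atom, discard $I$. If $x$ is gone and $I$ is a bundle, move its first member to the list and issue the rest of $I$, if any.
\item[R3.] If $I$ is a bundle with home level $l$ and $z\ge\min(L,l^+)$, move its members with keys in $Z$ to the list. Issue the rest of $I$, if any.
\item[R4.] If $z\le0$, or $z=L$, or $I$ is an atom with an irregular key, store $I$ in $Z$.
\item[R5.] Otherwise call $\op{Fetch}(Z,x)$. If $x$ is now gone, put $I$ back on the list. If not, set $I$ aside.
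\end{description}
When the list is empty, group the items set aside by the gadget of $F_Z$ that contains their vertex. Sort each group and issue it as a bundle, which $Z$ stores.

\Paragraph{Analysis}
A bundle has at most $2K$ members, and all its atoms have regular keys. Its key lies in its home. So a complete window leaves no bundle behind, and a bundle with an open home is handed only to descendants of that home.

If a bundle with home level $l$ becomes a member of one with home level $l'$, then $l<l'<l^+$, and so $(l')^+\le l^+$. Hence bundles are nested at most $h$ deep. Also, an abort moves a bundle whose home it closes to a level above that home, and R1 applies at the next hand-over. By induction, a bundle with an open home never gets past level $\min(L,l^+)$. So R3 applies only at exactly that level, and windows of level $L$ store only atoms.

\subsection{Forests}

Let $W$ have level $l\in[1,L)$. Its \emph{rank} $j$ is the number of 1-bits of $l$, and its gadgets will have at most $\kappa^j$ vertices. Its \emph{base} $B$ is its ancestor at level $l^-$. If $l^-=0$, the base is \emph{trivial}: $F_B$ has every vertex as a one-vertex gadget, and $\op{Fetch}(B,\cdot)$ does nothing.

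In this subsection $Z$ is the window being opened. The windows $W$ that occur are those whose levels are in the chain of the level of $Z$.

An edge with a gone head may be \emph{marked}. A mark lasts until the window that was being opened when it was made is closed. So a marked edge always has a gone head. An edge is \emph{usable} if it is $Z$-light and unmarked. Given a usable path from a waiting vertex to a gone vertex, to \emph{mark the path} means to find, by binary search, an edge on it with waiting tail and gone head, and to mark that edge.

$\op{Fetch}(W,x)$ calls $\op{Grow}(W,x)$ as long as $x$ is waiting and not in $F_W$. A call of \op{Grow} has a vertex set $S$ and a stack, both initially empty. It uses the following subroutine, for a waiting vertex $y\notin S\cup F_W$.

\medskip\noindent$\op{Take}(y)$:
\begin{enumerate}
\item Call $\op{Fetch}(B,y)$. If $y$ is now gone, return.
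\item From $y$, follow the pointers of $F_B$ as long as the next pointer is usable and its head is outside $S\cup F_W$. Let $r$ be the last vertex reached. If $r$ is gone, mark the path and repeat this step.
\item Add to $S$ the vertex $r$ and every vertex whose pointer path to $r$ in $F_B$ is $W$-light and avoids $S\cup F_W$. Push $r$ on the stack. We call this a \emph{drag} with \emph{root} $r$.
\end{enumerate}

\noindent$\op{Grow}(W,x)$ calls $\op{Take}(x)$. Then, while the stack is nonempty, it applies the first case below that fits, where $r$ is the top of the stack.
\begin{enumerate}
\item[(a)] If $r$ is gone, pop it.
\item[(b)] If $r$ is an anchor, or $r$ was the root of its gadget in a nontrivial base when it was dragged, or $|S|>\kappa^j-\kappa^{j-1}$, then publish at $r$ and stop.
\item[(c)] If no usable path from $r$ leaves $S$, postpone in $Z$, as one batch, all vertices reachable from $r$ by $Z$-light edges through waiting vertices only.
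\item[(d)] Otherwise take a simple usable path from $r$ that stays in $S$ until its last edge $(u,y)$, with $y\notin S$. If $u$ or $y$ is gone, mark the path up to that vertex. If neither is gone and $y\in F_W$, publish at $u$, give $u$ the pointer $(u,y)$, and stop; we call $(u,y)$ a \emph{joining edge}. In the remaining case call $\op{Take}(y)$.
\end{enumerate}

To \emph{publish at $q$}, add to $F_W$ all vertices of $S$ that have a $W$-light path to $q$ inside $S$. Give them pointers forming a tree with root $q$. The other vertices of $S$ are forgotten.

A joining edge may produce a gadget with more than $\kappa^j$ vertices. While this is so, \emph{cut} the gadget by deleting the pointer of a lowest vertex whose subtree has at least $\kappa^j/4$ vertices. In-degrees are at most two, so both sides have at least $\kappa^j/4$ vertices. Apart from cuts, pointers never change.

\Paragraph{Analysis}
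Case (b) keeps $|S|\le\kappa^j$. By induction on the rank, an anchor never has a pointer. It can therefore enter $S$ only as the root of a drag, and then the call stops at once. So a batch formed in (c) lies in $S$ and contains no anchor. Each of its outgoing edges is $Z$-light or $Z$-heavy, and (\ref{eq:batch}) follows.

Say that $Z$ \emph{touches} $v$ if $v$ is waiting when the opening of $Z$ begins, and $v$ is reachable by at most $(h+1)K$ $Z$-light edges from the vertex of an item to which R5 is applied in that opening. The recursion has depth at most $h$. Hence $Z$ touches every root of a drag, every tail of a newly marked edge or joining edge, and every vertex postponed during its opening.

A \emph{sink} is a vertex that is at some time the root of a gadget in a nontrivial forest. Let $D$ be the total number of drags.

\begin{lemma}\label{lem:forest}\
\begin{enumerate}
\item[(i)] When a call of $\op{Grow}(W,\cdot)$ ends, the root of each of its drags is gone or is in $F_W$.
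\item[(ii)] If $Z$ touches $v$, then $d(v)\in Z$. If $Z$ is also complete, then $v$ is finished by the time $Z$ is closed.
\item[(iii)] If $v\in F_W$, then $d(v)>\lo(W)-\mu(W)$. If moreover $v$ was gone when $W$ was opened, then $v$ is exceptional.
\item[(iv)] There are at most $Y+5D/\kappa$ sinks.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each vertex on the stack reaches the next one by a $Z$-light path inside $S$. So all of them reach the vertex at which the call publishes. Popped vertices are gone.

(ii) We have $d(v)\ge\lo(Z)$ because $v$ is waiting. The item has a regular key, which is therefore below $\hi(Z)-\mu(Z)$, and so $d(v)<\hi(Z)$. The vertex $v$ is not postponed in a proper ancestor of $Z$, so the second claim follows from Lemma~\ref{lem:correct} and its proof.

(iii) The vertex $v$ has a $W$-light path of fewer than $K$ edges to the vertex $q$ at which it was published. The vertex $q$ was waiting then, so $d(q)\ge\lo(W)$. This gives the first claim.

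The vertex $q$ was also waiting when $W$ was opened. If $v$ was gone at that moment, the path has an edge $(p,p')$ with $p$ gone and $p'$ waiting at that moment. By $(*)$, $p$ was finished and not merely postponed. Thus $d(p)<\lo(W)\le d(p')<d(p)+\mu(W)$, and $d(p)$ is irregular.

(iv) A new sink is an anchor, or comes from the size test in (b), or comes from a cut. A drag adds at most $\kappa^{j-1}$ vertices, so a call stopped by the size test has made at least $\kappa$ drags. The number of gadgets of $F_W$ with at least $\kappa^j/4$ vertices never decreases, and each cut increases it. So $F_W$ has at most $4/\kappa$ cuts per drag.
\end{proof}

\subsection{Counting the operations}

Stop the run after any step, and count the open windows below the top as aborted. Let $T$ be the value of the clock. Let $A$ be the sum, over the aborted windows, of $5\Gamma M_{l-1}$, where $l$ is the level of the window. We first show that work in aborted openings can be charged to $A$, and that $A$ is small.

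\begin{lemma}\label{lem:abort}
Consider the rule applications, drags, marks, postponements and issues made in opening and closing a window. Their number is at most $\Gamma/\Lambda$ per item handed to the window. While a window of level $l>l_0$ is open, the clock advances by $O(N_l)$. A window of any level $l$ holds $O(N_l)$ items. Finally, $A\le T/\Gamma+n^{0.9}$.
\end{lemma}

\begin{proof}
An item contains at most $(2K)^h$ atoms. In one opening, each atom accounts for $O(h)$ rule applications and at most $2^{(h+1)K+1}$ touched vertices. By Lemma~\ref{lem:forest}(i), a touched vertex is the root of at most $h$ drags in that opening. It accounts for $O(1)$ marks, postponements and issues. This proves the first claim.

Hence, while a window of level $l$ is open, any one step advances the clock by at most $10\Lambda\Gamma M_{l-1}\le N_l$. Step S1 then limits the total advance to $O(N_l)$. Every item in the window contains its own atom, which was either handed to the window or issued later. The top window holds $O(n)$ items.

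Step S1 chooses a window of level $l$ at most $T/N_l$ times. Each time, it adds at most $10\Lambda\Gamma N_l^{8/9}$ to $A$. Since $N_l^{1/9}\ge\Gamma^{10/3}$, the sum over all levels is at most $T/\Gamma$. The windows still open add at most $10\Lambda\Gamma M_{l_0}\le n^{0.9}$, because $M_{l_0}\le n^{8/9}$.
\end{proof}

The next lemma is the heart of the analysis.

\begin{lemma}\label{lem:drags}
$D=O(h^2n+h\Lambda(X+Y)+hA)$.
\end{lemma}

\begin{proof}
At most $A$ drags occur in openings of aborted windows. Consider the others that have a fixed root $r$. By Lemma~\ref{lem:forest}(ii), the complete windows touching $r$ lie on one path $P$ of the window tree. So do all the windows into which these drags go. By parts (i) and (ii) of that lemma, at most one of these drags goes into each window.

Take such a drag into $W$, of level $l$ and base $B$, made while opening $Z$. There are four kinds.

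\smallskip\emph{Kind 1: the base is trivial.} Then $l$ is a power of two. There are at most $h$ such drags with root $r$.

\smallskip\emph{Kind 2: $r$ has no pointer in $F_B$, or its pointer enters an exceptional vertex.} Then $r$ is a sink or is one of at most $2X$ other vertices. Each of these is the root of at most $\Lambda$ drags.

\smallskip\emph{Kind 3: the pointer $e=(r,v)$ is not usable, and $v$ is not exceptional.} Let $Z^*$ be the shallowest complete window touching $r$ during whose opening $e$ is at some moment unusable. Let $i$ be its level. For every window of $P$ below $Z^*$, either $e$ is not light for that window, or $v$ was gone when that window was opened. By Lemma~\ref{lem:forest}(iii), $e$ is not a pointer in such a window. Hence $l^-\le i$.

Also, $l$ is in the chain of the level of $Z$, and that level is at least $i$. So either $l$ is in the chain of $i$, or $l^-\le i<l$. Thus each edge causes at most $2h$ drags of this kind.

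\smallskip\emph{Kind 4: the pointer $(r,v)$ is usable and $v\in S\cup F_W$.} Consider the drag that took $v$, either in the current call or in the call that published $v$. Suppose that $r$ was in $F_B$ at that time. Its pointer was then already $(r,v)$, which is $W$-light. So $r$ was in $S\cup F_W$ after that drag. If that call published $v$, then $r$ is in $F_W$ too. Either way $r$ could not be dragged now.

Therefore $r$ entered $F_B$ after $v$ did, and at a time when $W$ was already open. In particular $(r,v)$ is a joining edge of $F_B$. It was made while opening some window $Z'$ that touches $r$.

If $Z'$ is aborted, this joining edge causes at most $h$ such drags, one for each window with base $B$ that was then open. These number at most $A$ in all. If $Z'$ is complete, then $r$ is finished by the time $Z'$ is closed, so $Z$ is $Z'$ or a descendant of it. As $W$ was open during the opening of $Z'$, the level $l$ is in the chain of the level of $Z'$. Only one member of that chain has base $B$. So the joining edge causes at most one such drag.

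\smallskip
Let $D_j$ count the drags into windows of rank $j$, with $D_0=0$. Let $E_j$ count those among them that are not charged to a joining edge from a complete opening. Forests of rank $j-1$ have at most $D_{j-1}$ joining edges, so $D_j\le E_j+D_{j-1}$. With Lemma~\ref{lem:forest}(iv),
\[
D\le h\sum_jE_j\le h\bigl(5hn+\Lambda(Y+5D/\kappa+2X)+2A\bigr).
\]
The coefficient of $D$ on the right is $5h/\Lambda\le1/2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:issues}
$T=O(hn+\Lambda Y+J\Lambda X)$. The rules R1--R5 are applied $O(hT+h^2n+\Lambda X)$ times in all.
\end{lemma}

\begin{proof}
We count the issues by their source.

\smallskip\emph{Atoms, R1 and R2.} At most $2n+1+A$ atoms are created. Rule R1 issues at most $A$ items, since it applies only to bundles made in aborted windows. Rule R2 is applied at most $h+1$ times for each atom that it discards.

\smallskip\emph{New bundles.} The \emph{tree} of a bundle is the union of the pointer paths from its members' vertices to the root of their gadget, taken when the bundle is created. Bundles with the same home $H$ have vertex-disjoint trees, whose roots are sinks. By Lemma~\ref{lem:forest}(iii) and the regularity of the keys, each tree vertex $v$ satisfies
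\begin{equation}\label{eq:tree}
\lo(H)-\mu(H)<d(v)<\hi(H).
\end{equation}
In particular $d(v)\in H$ if $d(v)$ is regular.

A sink with a regular distance is therefore the root in at most $\Lambda$ complete homes. A sink with an irregular distance is the root in $O(J\Lambda)$ complete homes, since (\ref{eq:tree}) allows two intervals of each length, and an interval is complete at most once per level. So the number of bundles is
\[
O\bigl(\Lambda(Y+D/\kappa)+J\Lambda X+A\bigr).
\]

\smallskip\emph{Rule R3.} Suppose R3 is applied to one bundle, with home $H$ of level $l$, in complete windows $Z_1,\dots,Z_p$. These have level $\min(L,l^+)$ and are disjoint. Rule R2 did not apply, so each $Z_k$ contains the distance of a vertex of the bundle's tree. If $p\ge2$, then for each $k$ some tree edge has endpoints $v,v'$ with $d(v)\in Z_k$ and $d(v')\notin Z_k$. Charge the application to that edge and its endpoint $v$.

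Fix the edge and $v$. All the windows $Z_k$ that charge them contain $d(v)$. So these windows and the corresponding homes lie on one path, and each home on it contributes at most one charge. If $d(v')$ is irregular, this gives at most $\Lambda$ charges. Otherwise let $i$ be the last level on the path whose window contains $d(v')$. By (\ref{eq:tree}) we have $l\le i<l^+$, so there are at most $h$ charges.

Hence the number of applications of R3 is at most the number of bundles plus $O(hn+\Lambda X+A)$.

\smallskip
Adding these bounds and using Lemma~\ref{lem:drags} gives $T=O(hn+\Lambda Y+J\Lambda X+hA)$. Lemma~\ref{lem:abort} absorbs the last term.

It remains to count R4 and R5. An atom is stored by R4 in at most one complete window per level. This happens at $O(h^2)$ levels if its key is regular, and at $O(\Lambda)$ levels otherwise.

An application of R5 is followed by R2 or makes the item a member of a bundle. A member that leaves by R1 is issued. One that leaves by R2 is then discarded or issued itself. One that leaves a bundle of home level $l$ by R3 goes on the work list at level $\min(L,l^+)$, and the lowest 1-bit of $l^+$ is higher than that of $l$. So an item becomes a member at most $h$ times per issue.
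\end{proof}

\subsection{Implementations}

A window of level $L$ stores its atoms in the queue of (T2), at a cost of $O(\log K)$ per operation. If it is aborted, its atoms are inserted into its parent one at a time. The other windows use the following structure.

\begin{lemma}\label{lem:pool}
The items of a window of level $l<L$ can be stored so that S3 is supported. The amortized cost is $O(\log K)$ per item inserted or handed to a child. Moving all items of an aborted window of level $l<L$ to its parent costs $O(M_{l-1}\log K)$ amortized time.
\end{lemma}

\begin{proof}
Write $N=N_l$ and $M=M_l$. The items are kept in three parts:
\begin{itemize}
\item a \emph{front}, holding all keys in some range $[\alpha,\beta)$;
\item a sequence of \emph{blocks}, ordered among themselves but unsorted inside, each with its size and minimum;
\item an unsorted \emph{buffer}.
\end{itemize}
A new item goes to the front if its key is in $[\alpha,\beta)$, and to the buffer otherwise. Initially that range is empty.

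The range $[\alpha,\beta)$ is tiled by its maximal aligned subintervals, of which there are $O(J2^\gamma)$. The tile of a key $k$ is determined in constant time by the leading digits at which $k$ differs from $\alpha-1$ and from $\beta$. The front keeps a list for each tile, and keeps the nonempty tiles in the structure of (T3). Each operation costs $O(\log K)$. One such structure per level is allocated in advance.

To \emph{regroup}, empty the front into the buffer. Add each buffered item to the last block with a smaller minimum, or to the first block if there is none; create a block if no block exists. Split each block of more than $2M$ items by (T1). Then concatenate adjacent blocks as long as their combined size is at most $M$. Afterwards each block has at most $2M$ items, and any two adjacent blocks have more than $M$ together. By Lemma~\ref{lem:abort} there are $O(N^{0.2})$ blocks.

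In S3, if the front is empty or has more than $5M$ items, first regroup and move the first two blocks to the front. In that case set $\alpha=t$, and let $\beta$ be the minimum of the third block, or the end of the window if there is no third block. Then hand over the first nonempty tile.

On an abort, the child regroups, and its blocks are put before the parent's blocks. The parent empties its front into its buffer and makes the range of its front empty.

To distribute $p$ buffered items, apply (T1) to them together with the block minima. Then sort by comparisons just the parts that contain a minimum. This takes $O(p+N^{0.2}\sqrt N\log N)=O(p+M)$ time, and only $O(p)$ if there were no blocks.

If there were blocks, then one of three things has happened since the previous regrouping: more than $M$ items were handed over, or more than $M$ were inserted, or a child was aborted. That event pays for the $O(M)$ term. Items that entered the front and were not handed over are paid for by the insertions that overfilled it, or by the abort.

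Splits are paid for by the potential $\sum\max(0,\mathrm{size}-M)$, summed over blocks. Adding an item raises it by at most one. A child's blocks do not raise it, since $2M_{l+1}\le M_l$.
\end{proof}

\Paragraph{Packing gadgets into words}
Within each window of level $0$, we give vertices, windows, gadgets and calls of \op{Grow} consecutive \emph{names} as they are first needed. Arrays translate names back to objects.

By Lemma~\ref{lem:abort}, such a window sees $O(N_0)$ atoms and has $O(\Lambda N_0)$ aborted descendants. It has $O(\Lambda N_0)$ complete descendants, since each contains the key of an atom. Each opening needs $O(\Gamma N_0)$ names. So names have $O(\log N_0)=O((\log n)/K^6)$ bits.

A vertex in a gadget, or in a set $S$, is represented by a record of $O(h)$ such fields:
\begin{itemize}
\item its name, its pointer, and the name of the call that published it;
\item for each outgoing edge $e$, the name of its head, the value $\lfloor\log w(e)\rfloor$, and the name of the window that marked it, if any;
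\item for each level that has the present level as base, a pair (window, call) telling where the vertex was last published at that level.
\end{itemize}
The trivial forest is an array of such records. A drag copies records and clears their pointers and pairs. A whole gadget fits in one word, and so do the names of the open windows of positive level.

Consider any operation that reads at most $p=K^2$ packed fields and outputs a list of at most $p$ of them, chosen according to their relative order alone. It takes constant time, by the methods of fusion trees~\cite{FW}. Multiplications and masks lay out all $p^2$ pairs of fields. One subtraction compares them, and one multiplication gathers the $p^2$ result bits. These bits index a table of masks, and the mask selects the output from $p$ copies of the input. Only $O((\log n)/K^2)$ bits are used, and the tables take $n^{o(1)}$ time to build.

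Following pointers, dragging, finding the path in (d), forming a tree, joining, cutting, and reading or writing fields are all operations of this form.

\Paragraph{Locating a vertex}
Each call that publishes keeps a packed table mapping its vertices to the names of their current gadgets. To locate $v$ in $F_W$, first locate it in $F_B$ and read its pair for the level of $W$. If the pair names $W$, consult the table of that call. This takes $O(h)$ time in all.

When a call publishes, it writes these pairs into the gadgets of $F_B$ from which it dragged. It also writes them into both sides of every cut made in $F_B$ during the call. This costs $O(1)$ per drag and per cut.

In a cut, the side containing vertices of fewer calls gets a new name, and the tables of those calls are updated. The vertices of one call form a connected part of a gadget, so at most one call occurs on both sides. Use the potential $\sum c\log c$, summed over gadgets, where $c\le2K$ is the number of calls in the gadget. It shows that the updates cost $O(\log K)$ amortized time per publication or cut.

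A new mark is written into the trivial forest, into the forests of the current chain, and into the sets $S$ of the active calls. This takes $O(h)$ time. While the mark lasts, the only other forests in use are newer ones, whose records are copied from these. So the mark is visible wherever it is needed.

\Paragraph{Analysis}
We can now prove Theorem~\ref{thm:main}. Correctness is Lemma~\ref{lem:correct}.

In complete openings, each vertex is postponed at most once and each edge is marked at most once, by Lemma~\ref{lem:forest}(ii). So there are $O(n+A)$ postponements and marks. Each call of \op{Take} ends in a drag or finds that its argument has just been postponed. The latter happens at most $h$ times per postponement. Every iteration of \op{Grow} pops a root, postpones, marks, publishes or calls \op{Take}.

Each of these operations costs $O(\log K)$ amortized time, counting a postponement once per vertex. So does each issue and each rule application, including its share of Lemma~\ref{lem:pool} and of the sorting of bundles. Closing a window costs $O(\log K)$ per postponed vertex, using a binary heap for each batch. Moving items on aborts costs $O(A)$. Time-outs are detected by keeping prefix minima of the deadlines on the stack.

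By Lemmas~\ref{lem:abort}--\ref{lem:issues}, the total time is
\[
O\bigl((h^2n+h\Lambda Y+hJ\Lambda X)\log K\bigr).
\]
This bound holds for every prefix of the run, so the algorithm terminates. By (\ref{eq:XY}) and $\log K=2h^2$, its expectation is $O(h^4n)$. In terms of the input graph, this is $O(m(\log\log\log n)^4)$. \qed

\section{Conclusions}\label{sec:con}

Approximate order is enough to compute exact distances, if the approximation is guided by the graph. The resulting bound is better than the one given by any known integer priority queue on sparse graphs. It is of theoretical interest only, since the parameters are meaningful only for enormous $n$.

The natural goal is linear time, and we have not reached it. Theorem~\ref{thm:approx} achieves it for error $1/\mathrm{polylog}(n)$. Achieving it for every error $1/\mathrm{polynomial}(n)$ would give exact distances in linear time for polynomially bounded weights. We have not tried to optimize the exponent $4$. However, a linear bound would need more than tuning, because every vertex that we fetch passes through a chain of up to $h$ forests.

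Two smaller questions also remain. One is whether the algorithm can be made deterministic. The other is whether the factor $(\log\log\log n)^4$ can be moved from $m$ to $n$.

\end{document}
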